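\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\cc}{\mathsf{c}}
\newcommand{\tP}{\widetilde P}
\newcommand{\tT}{\widetilde T}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

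\begin{document}

\title[Eigenfunctions and eigenvalues for a white noise potential]
{Eigenfunction bounds, quantum unique ergodicity and GOE statistics for a
Schr\"odinger operator with white noise potential on the three-torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the high energy spectrum of $H=-\Delta+\xi$ on $\T^3$, where $\xi$ is white
noise. We show that almost every realization of this one operator obeys the three
main predictions of quantum chaos. Its normalized eigenfunctions are $O(\la^\e)$ in
the sup-norm, they equidistribute in phase space without exceptional subsequences,
and its eigenvalues, unfolded by Weyl's law, have the local statistics of the
Gaussian orthogonal ensemble. The last result confirms, for this model, a prediction
of Gor'kov and Eliashberg and of Efetov. One step of the proof resembles the absorption argument
that Blair, Sire and Sogge used for critically singular potentials. By following the
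resolvent along a Brownian flow of potentials we pass from unit spectral bands down to
nearly the mean eigenvalue spacing.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the eigenfunctions and eigenvalues of the Schr\"odinger operator
\begin{equation}\label{1.1}
H=-\Delta+\xi(x)\quad\text{on }\ \T^3=\R^3/\Z^3,
\end{equation}
where $\xi$ is real Gaussian white noise. This is the standard model of an electron in
a small grain of disordered metal. Gor'kov and Eliashberg~\cite{GE} proposed in 1965
that the energy levels of such a grain follow random matrix statistics, and
Efetov~\cite{Ef} derived this for the white noise potential by a nonrigorous
supersymmetric calculation. Bohigas, Giannoni and Schmit~\cite{BGS} conjectured the
same statistics for a single quantum system with chaotic classical dynamics. The
companion predictions for eigenfunctions are quantum unique ergodicity~\cite{RS} and
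sup-norm bounds of the form $O(\la^\e)$, as in~\cite{IS}. We shall prove all three for
\eqref{1.1}.

Since $\xi$ is a distribution, \eqref{1.1} must be renormalized. Let $\xi^\e$ be a
mollification of $\xi$. By the work of Labb\'e~\cite{Lab} and of Gubinelli, Ugurcan and
Zachhuber~\cite{GUZ}, there are constants $c_\e$ such that $-\Delta+\xi^\e+c_\e$
converges in probability, in the norm resolvent sense and together with each
eigenvalue, to a self-adjoint operator $H$ which is bounded below and has compact
resolvent. We need nothing else from these papers. The operator is determined up to
an additive constant, and any choice will do.

Let $E_1\le E_2\le\dots$ be the eigenvalues of $H$, let $e_j$ be a corresponding real
orthonormal basis, and put $\la_j=\max(E_j,0)^{1/2}$. We write
$\chi_{[\la,\la+s]}$ for the projection onto the span of the $e_j$ with
$\la_j\in[\la,\la+s]$.

\begin{theorem}\label{thm1}
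Almost surely, for every $\e>0$ there is a $C<\infty$ so that
\begin{equation}\label{1.2}
\|\chi_{[\la,\la+s]}f\|_{L^\infty(\T^3)}\le C\la s^{1/2}\|f\|_{L^2(\T^3)},
\quad\text{if }\ \la\ge1\ \text{ and }\ \la^{-2+\e}\le s\le1,
\end{equation}
and
\begin{equation}\label{1.3}
\|e_j\|_{L^\infty(\T^3)}\le C(1+\la_j)^\e,\quad j=1,2,\dots.
\end{equation}
\end{theorem}

\begin{theorem}\label{thm2}
Almost surely, for every classical pseudodifferential operator $A$ of order zero,
$\langle Ae_j,e_j\rangle$ converges as $j\to\infty$ to the average of the principal
symbol of $A$ over $\T^3\times S^2$.
\end{theorem}

The case $s=1$ of \eqref{1.2} is the sup-norm case of the spectral projection bounds
of Sogge~\cite{So}, which Blair, Sire and Sogge~\cite{BSS} extended to potentials
in the intersection of $L^{3/2}$ and the Kato class. Both theorems are false when
$\xi\equiv0$. There are then eigenfunctions of size $\la^{1/2}$, and plane waves do not
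equidistribute in direction.

To state our result on eigenvalues, we unfold them by setting
\begin{equation}\label{1.4}
y_j=\frac{\la_j^3}{6\pi^2},\qquad \Xi=\{y_j\}_{j\ge1}.
\end{equation}
Let $\Sine$ denote the bulk scaling limit of the Gaussian orthogonal ensemble (GOE),
normalized to have intensity one.

\begin{theorem}\label{thm3}
As $y\to\infty$, the point process $\Xi-y$ converges in law to $\Sine$. Moreover, for
almost every realization of $\xi$,
\begin{equation}\label{1.5}
\lim_{Y\to\infty}\frac1Y\int_0^Y\phi(\Xi-y)\,dy=\E\,\phi(\Sine)
\end{equation}
for every bounded, vaguely continuous function $\phi$ of a point configuration.
\end{theorem}

\begin{corollary}\label{cor1}
Almost surely, the empirical distribution of the spacings $y_{j+1}-y_j$, $j\le J$,
converges weakly as $J\to\infty$ to the GOE spacing distribution.
\end{corollary}

Note that \eqref{1.5} and the corollary involve one fixed operator, with no ensemble
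average and no small parameter. As far as we know, these are the first operators of
the form $-\Delta_g+V$ on a compact manifold for which GOE statistics have been
proved. We make no claim about the conjectures in \cite{BGS}, \cite{IS} and \cite{RS}
for smooth metrics, where the chaos has to come from the geodesic flow.

Let us describe the earlier work. For white noise potentials, eigenfunction bounds on
surfaces were obtained by Mouzard and Zachhuber~\cite{MZ}, and Strichartz estimates
with a loss on $\T^3$ by De Vecchi, Ji and Zachhuber~\cite{DJZ}. These results treat
$H$ as a perturbation of $-\Delta$. Eigenvalue statistics at high energy are
understood in one dimension~\cite{DL}. For weak random potentials that are functions,
Erd\H os, Salmhofer and Yau~\cite{ESY} and Black, Drogin and Hern\'andez~\cite{BDH}
proved diffusion somewhat beyond the scattering time, and the recent
preprint~\cite{OA1} obtains absolutely continuous spectrum on $\Z^d$, $d\ge3$. Random
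matrix statistics are known for several ensembles of growing size. These include
discrete Schr\"odinger operators on certain long boxes with vanishing
disorder~\cite{VV}, band matrices~\cite{YY}, \cite{DYYY}, and weakly disordered random
regular graphs~\cite{OA2}. For hyperbolic surfaces, Rudnick~\cite{Ru} obtained the GOE
variance of linear statistics after averaging over surfaces of large genus.

One step of our proof resembles the argument of \cite{BSS}. There one uses a parametrix to write
$$u=T_\la\bigl((-\Delta_g+V-(\la+i)^2)u\bigr)+R_\la u-T_\la(Vu).$$
Although $V$ is large, it can be cut into pieces that are small in a critical norm.
The last term is then at most half of the left side in $L^p$, while $R_\la u$ only
requires an $L^2$ bound. We use an identity of this kind to remove the frequencies of
$\xi$ that are much larger than $\la$. The remaining frequencies scatter a wave once
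per unit length and cannot be removed. We cut them into infinitesimal independent
pieces. The main step, \eqref{4.12} below, shows that these contribute to the $L^4$
norm of the resolvent kernel only a small multiple of that norm, plus terms that are
controlled in $L^2$. Here $4$ is the critical exponent $p_c$ of \cite{So} and
\cite{BSS}.

We also borrow several other ideas. Following a resolvent along characteristics is
standard in random matrix theory, see \cite{vSW}. The equation for the squared
resolvent kernel comes from \cite{EKYY}, and its dynamical form from \cite{DY}. The
role of the $L^4$ norm in the Anderson model was pointed out in \cite{BDH}. The closest
argument to our \S\ref{sec4} is in \cite{OA1}, which on the lattice propagates the
entrywise square of the resolvent, its fourth moments, and an operator built from its
squared modulus. In \S\ref{sec3} we use the exponential transform of \cite{HL} and
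\cite{GUZ}. In \S\ref{sec5} we dominate the modulus of the resolvent by imaginary
parts, as in \cite{CES}. Our last step is the theorem of Landon, Sosoe and
Yau~\cite{LSY} on matrices with a small GOE component. Reducing a noise that is not of
GOE type to that setting is in the spirit of \cite{CL}. The ingredient that makes this
possible here is Proposition~\ref{prop4}, which says that neighboring eigenfunctions
have Gaussian fourth moments.

Section~\ref{sec2} fixes notation and records what we need about the free resolvent.
Section~\ref{sec3} deals with the high frequencies of the noise. We prove
Theorems~\ref{thm1}, \ref{thm2} and \ref{thm3} in \S\S\ref{sec4}, \ref{sec5} and
\ref{sec6}, respectively.

\section{Some background}\label{sec2}

\subsection{Rescaling and notation}

Fix a large $\la$ and put
\begin{equation}\label{2.1}
n=\la^3,\qquad g=\la^{-1/2},\qquad \delta=\la^{-1/5},\qquad \kappa=\la^{1/100}.
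\end{equation}
From now on we work on $\R^3/\la\Z^3$, which has volume $n$, and $|x|$ is the distance
to the origin. A dilation turns $\la^{-2}H$ into an operator $H^\la$ on this torus,
which we study at energies near $1$. We write $\int dk$ for
$n^{-1}\sum_{k\in2\pi\la^{-1}\Z^3}$. A stationary field has \emph{density} $s(k)$ if its
covariance is $\int s(k)e^{ik\cdot(x-y)}dk$. The potential of $H^\la$ has density
$g^2$.

We identify operators with their kernels. We write $A^\tp$ for the transpose,
$\|A\|_{p\to q}$ for the $L^p\to L^q$ norm, $\|A\|=\|A\|_{2\to2}$, and $A_\perp$ for the
compression of $A$ to functions of mean zero. The pairing $(f,f')=\int ff'$ is
bilinear. An event has \emph{overwhelming probability} if, for each $D$, its
probability is at least $1-n^{-D}$ for large $\la$. The notation $X\prec Y$ means
that, for each $\e>0$, $|X|\le n^\e Y$ with overwhelming probability.

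Fix a radial $\chi\in C_0^\infty(\R^3)$, $0\le\chi\le1$, which is one for $|k|\le2$ and
zero for $|k|\ge3$. Let $P=\chi(D)$, and let $\tP$ be the projection onto the space
$\mathcal L$ of functions with frequencies $|k|\le3$. Let $\cc$ and $\cc_1$ be the
convolution kernels of $\chi(D/\kappa)$ and $\chi(D/3)$. The operator with kernel
$\cc(x-y)A(x,y)$ is
$$\cc\circ A=\int\chi(k/\kappa)\,e^{ik\cdot x}Ae^{-ik\cdot x}\,dk.$$
Thus $A\mapsto\cc\circ A$ preserves positivity, as does $A\mapsto\cc_1\circ A$, and
\begin{equation}\label{2.2}
\|\cc\circ A\|\lesssim\min\bigl(\kappa^3\|A\|,\|A\|_{1\to\infty}\bigr),\qquad
\|\cc_1\circ A\|\lesssim\min\bigl(\|A\|,\|A\|_{1\to\infty}\bigr).
\end{equation}
For functions with frequencies $|k|\le6$, each $L^p$ norm is comparable to the
$\ell^p$ norm over a grid of small fixed mesh. We shall therefore take union bounds
over $O(n)$ points without comment.

We need a continuous form of the matrix Freedman inequality~\cite{Tr}. It includes
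Gaussian matrix series as a special case.

\begin{lemma}\label{mart}
Let $\beta_\alpha$ be independent Brownian motions and let
$N_t=\sum_\alpha\int_0^tA_\alpha\,d\beta_\alpha$, with adapted matrices $A_\alpha$ of
size at most $n^C$. Suppose that
$\mathcal V_t=\int_0^t(\|\sum A_\alpha A_\alpha^*\|+\|\sum A_\alpha^*A_\alpha\|)\,ds\le n^C$.
Then $\|N_t\|\prec\mathcal V_t^{1/2}+n^{-10}$, simultaneously for all $t$.
\end{lemma}

\begin{proof}
Replace $N_t$ by its Hermitian dilation. By It\^o's formula,
$\tr\exp(\theta N_t-\theta^2\mathcal V_t/2)$ is a supermartingale. Hence, with
overwhelming probability, $\|N_t\|\le n^\e/\theta+\theta\mathcal V_t/2$ for all $t$.
Use this for $O(\log n)$ dyadic values of $\theta$.
\end{proof}

\subsection{The free resolvent}

Let $R^0=(1-\Delta)^{-1}$, $M=M(z)=(-\Delta-z)^{-1}$ and $\sM=PMP$. Periodizing the
Euclidean kernel gives
\begin{equation}\label{2.3}
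M(x,y)=\frac{e^{i\sqrt z|x-y|}}{4\pi|x-y|}+O(\la^{-1}),\quad\text{if }\
|\Re z-1|\le\tfrac12,\ \ \la^{-1}\lesssim\Im z\le1.
\end{equation}
If also $|z-1|\lesssim\delta$, we may replace $\sqrt z$ by $1$ with an error
$O(\delta)$. Let $m$ be the integral over $\R^3$ of $e^{i|x|}/4\pi|x|$ against the
Euclidean kernel of $\chi^2(D)$. Since $\sin|x|/|x|$ is the Fourier transform of the
normalized measure on $S^2$, we have $\Im m=1/4\pi$.

\begin{lemma}\label{free}
Let $|\Re z_0-1|\le2\delta$, $\la^{-1}\lesssim\eta_0=\Im z_0\le2\delta^2$ and
$\sM=\sM(z_0)$. Let $T^0$ and $\tT^0$ have kernels $|\sM(x,y)|^2$ and $\sM(x,y)^2$. Then
\begin{equation}\label{2.4}
|\sM(x,y)|\lesssim\jb{x-y}^{-1},\qquad \sM(x,x)=m+O(\delta),\qquad
\|\tT^0\|\lesssim\delta/\eta_0.
\end{equation}
If $0\le t\le\min(g^2,4\pi\eta_0)$, then $\Theta_t=T^0_\perp(1-tT^0_\perp)^{-1}$, extended by
zero on constants, satisfies
\begin{equation}\label{2.5}
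\|\Theta_t\|\lesssim\eta_0^{-1},\qquad \|\Theta_t\|_{1\to2}\lesssim1.
\end{equation}
\end{lemma}

\begin{proof}
The first two claims follow from \eqref{2.3}. The symbol of $\tT^0$ at $q$ is
$$-\int_0^\infty\!\!\int_0^\infty e^{i(s+s')z_0}
\int\chi^2(k)\chi^2(q-k)e^{-is|k|^2-is'|q-k|^2}\,dk\,ds\,ds'.$$
By Poisson summation and stationary phase, the inner sum is
$O(\jb{\tau}^{-3/2}(1+\tau/\la)^3)$ with $\tau=s+s'$. So the symbol is
$O(\eta_0^{-1/2})=O(\delta/\eta_0)$.

The symbol of $T^0$ is $\varsigma(q)=\int|\sM(x,0)|^2\cos(q\cdot x)\,dx$. Since
$M^*M=\Im M/\eta_0$, we have $|\varsigma(q)|\le\varsigma(0)\le\Im\sM(0,0)/\eta_0$, and so
$t\varsigma(0)\le1+O(\delta)$. If $q\ne0$, the set where $\cos(q\cdot x)>1-\e^2$ has
measure $O(\e n)$, and the integral of $\jb x^{-2}$ over it is $O(\e^{1/3}\la)$. Therefore
$$t\varsigma(q)\le(1-\e^2)(1+O(\delta))+C\e^{7/3}\le1-c$$
for a small fixed $\e$. This yields \eqref{2.5}, because $\jb x^{-2}\in L^2(\R^3)$.
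\end{proof}

\section{The high frequencies of the noise}\label{sec3}

\subsection{Renormalization}

The following definition contains all that we shall retain about the singular part of
the potential.

\begin{defn}\label{adm}
A real self-adjoint operator $H_0\ge-\frac12$ with compact resolvent is
\emph{admissible} if $\mathcal R=(H_0+1)^{-1}-R^0$ satisfies
\begin{equation}\label{3.1}
\|\mathcal R\|_{\infty\to\infty}\le g\kappa,\qquad \|\mathcal R\|\le g\kappa^{-1/3},\qquad
\|\tP\mathcal R\tP\|\le g^2\kappa^{-1/3}.
\end{equation}
\end{defn}

After enlarging the probability space, we can write the potential of $H^\la$ as
$\xi_0+\xi_1$, where the two fields are independent and have densities
$g^2(1-\chi(k/\kappa))$ and $g^2\chi(k/\kappa)$.

\begin{prop}\label{propUV}
There is a number $d$, with $|d|\le g\kappa^2$, so that $H_0=H^\la-\xi_1-d$ depends only
on $\xi_0$. With overwhelming probability $H_0$ is admissible, and remains so after
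adding any real potential bounded by $g^2/\kappa$.
\end{prop}

\begin{proof}
Until the last paragraph we replace $\xi_0$ by its mollification. All bounds will be
uniform in the mollification parameter. Let $C^s$ be the H\"older--Zygmund spaces and
let $\odot$ be Bony's resonant product. Define
\begin{gather*}
X=-R^0\xi_0,\qquad Q_2=|\nabla X|^2-c_1,\qquad Y=R^0Q_2,\\
Q_3=\nabla X\cdot\nabla Y,\qquad Q_4=|\nabla Y|^2-c_2,\qquad Q_4'=X\odot Q_3,
\end{gather*}
where $c_1$ and $c_2$ make $Q_2$ and $Q_4$ have expectation zero. We claim that
\begin{equation}\label{3.2}
\begin{gathered}
\|X\|_\infty\prec g\kappa^{-2/5},\quad \|Y\|_\infty\prec g^2\kappa^{-2/5},\quad
\|X\|_{C^{0.45}}\prec g,\quad \|Y\|_{C^{0.9}}\prec g^2,\\
\|Q_3\|_{C^{-0.55}}\prec g^3,\qquad \|Q_4\|_{C^{-0.1}}+\|Q_4'\|_{C^{-0.1}}\prec g^4.
\end{gathered}
\end{equation}

By hypercontractivity, a stationary field in a Wiener chaos of bounded order, with
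mean $O(A)$ and density $O(A^2\jb q^{-3-2s})$, has $C^{s'}$ norm $\prec A$ for $s'<s$.
So we only have to bound densities. An exponent $a+$ will mean $a+\e$ for every
$\e>0$. The density $\Gamma$ of $X$ is even, is at most $g^2\jb k^{-4}$, and vanishes
for $|k|\le\kappa$. The density of a Wick product is dominated by the convolution of
the densities. Hence $Y$ has density $O(g^4(\kappa+|q|)^{-1}\jb q^{-4})$, and the first
line of \eqref{3.2} follows.

The third chaos component of $Q_3$ has density
$\lesssim g^6\int\jb k^{-2}\jb{q-k}^{-3}dk\lesssim g^6\jb q^{-2+}$. The first chaos
component is obtained by applying to $X$ the multiplier
$$-2\int\Gamma(k)\,(k\cdot q)\,\frac{k\cdot(q-k)}{\jb{q-k}^2}\,dk.$$
The fraction is $-1+O(\jb q/\jb{q-k})$, and the constant contributes nothing since
$\Gamma$ is even. So the multiplier is $O(g^2\jb q^{1+})$, and $Q_3$ has density
$O(g^6\jb q^{-2+})$.

We next check that each nonconstant component of $Q_4$ and $Q_4'$ has density
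$O(g^8\jb q^{-3+})$. For the Wick product in $Q_4$ this is the bound for
$\int\jb k^{-3}\jb{q-k}^{-3}dk$. The symbol $\varpi(k,q-k)$ of $\odot$ is supported
where $\jb k\approx\jb{q-k}\gtrsim\jb q$. So for the Wick products of $X$ with the
components of $Q_3$ it is the bound for $\int_{\jb k\gtrsim\jb q}\jb k^{-6+}dk$.
Contracting $X$ with the factor $\nabla X$ of $Q_3$ applies to $\nabla Y$ a multiplier
of size
$$\Bigl|\int\Gamma(k)\,k\,\bigl(\varpi(k,q-k)-1\bigr)\,dk\Bigr|
\lesssim g^2\int\jb k^{-3}\min(1,\jb q/\jb k)\,dk\lesssim g^2\jb q^{0+},$$
which is acceptable. There remain the single contraction in $Q_4$ and the contraction
of $X$ with a factor inside $Y$ in $Q_4'$. These are Wick quadratic forms in
$\hat X(k_1)\hat X(k_2)$ whose kernels are dominated by $g^2|k_1||k_2|$ times,
respectively,
$$\int\jb k^{-2}\jb{k+k_1}^{-1}\jb{k-k_2}^{-1}dk\quad\text{and}\quad
\int_{\jb k\gtrsim\jb{k_1+k_2}}\jb k^{-3}\jb{k-k_2}^{-1}dk.$$
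Both integrals are $O((\jb{k_1}\jb{k_2})^{-1/2+})$. So the densities are
$\lesssim g^8\int\jb k^{-3+}\jb{q-k}^{-3+}dk$, as required. Finally, $X(x)$ is
independent of $\nabla X(x)$, and by stationarity
$$\E Q_4'=\E[XQ_3]=\tfrac12\E[X^2(Q_2-Y)]=-\tfrac12\E[X^2Y]=O(g^4).$$
This proves \eqref{3.2}.

Put $\Phi=X+Y$, $H_0^\e=-\Delta+\xi_0+c_1+c_2$ and $\mathcal Z=e^{2\Phi}(2Q_3+Q_4)$. A
direct calculation gives
$$e^\Phi(H_0^\e+1)e^\Phi=1-\Delta+\mathcal B,\qquad
\mathcal B=-\nabla\cdot(e^{2\Phi}-1)\nabla+e^{2\Phi}(1-\Phi)-1-\mathcal Z.$$
By \cite[Lemma 2.7]{GIP}, if $F$ is smooth and $\|f\|_{C^{0.45}}\le1$, then
$\|F(f)\odot h-F'(f)(f\odot h)\|_{C^{0.35}}\lesssim\|h\|_{C^{-0.55}}$. We apply this to
$e^{2X}\odot Q_3$. The other products in $\mathcal Z$ are covered by the usual paraproduct
bounds, and so $\|\mathcal Z\|_{C^{-0.55}}\prec g^3$. Consequently
$\mathcal B:C^{1.4}\to C^{-0.6}$ has norm $\prec g$. Since
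$$(H^\e_0+1)^{-1}=e^\Phi(1-\Delta+\mathcal B)^{-1}e^\Phi,$$
a Neumann series gives $\|\mathcal R\|_{\infty\to\infty}\prec g$.

Writing $\mathcal Z=(1-\Delta)R^0\mathcal Z$, we see that $\mathcal Z:H^1\to H^{-1}$ has
norm $\prec g^3$. So in this norm $\mathcal B$ equals $X-2\nabla\cdot X\nabla$ up to an error
$\prec g^2\kappa^{-2/5}$. In particular $H_0^\e+1>0$, and up to an error of the same size on
$L^2$,
$$\mathcal R=XR^0+R^0X-R^0(X-2\nabla\cdot X\nabla)R^0.$$
The right side has norm $\prec g\kappa^{-2/5}$. Its compression to $\mathcal L$
vanishes, since $X$ has no frequencies below $\kappa$. Thus \eqref{3.1} holds with room
to spare, and $|\inf\operatorname{spec}H_0^\e|\prec g$.

The mollified version of $H^\la$ is $H_0^\e+\xi_1^\e+d_\e$ with $d_\e$ deterministic.
Its lowest eigenvalue tends to $\la^{-2}E_1$ in probability, and
$\|\xi_1^\e\|_\infty\prec g\kappa^{3/2}$. Hence $|d_\e|\le g\kappa^2$ for small $\e$.
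Along a subsequence $d_\e\to d$ and $H_0^\e\to H^\la-\xi_1-d$ almost surely in the norm
resolvent sense. The limit is a function of $\xi_0$. The above bounds hold for
infinitely many terms of the subsequence with overwhelming probability, and they then
pass to the limit.
\end{proof}

\subsection{A parametrix}

Fix a deterministic admissible $H_0$. Let $\varphi_\alpha$ be the nonzero functions
obtained by applying $\chi(D/\kappa)^{1/2}$ to the real orthonormal Fourier basis, so
that $\sum\varphi_\alpha(x)\varphi_\alpha(y)=\cc(x-y)$. Put
$F^0=(1-P^2)(-\Delta-1)^{-1}$ and $\sigma=\int\cc(x)F^0(x,0)\,dx=O(\kappa)$. For
$0\le t\le g^2$ define
\begin{equation}\label{3.3}
V_t=\sum_\alpha\beta_\alpha(t)\varphi_\alpha,\qquad H_t=H_0+V_t+\sigma t,\qquad
R_t=(H_t+1)^{-1}.
\end{equation}
Given $\xi_0$, we can realize $H^\la$ as $H_{g^2}+d-\sigma g^2$. With overwhelming
probability
\begin{equation}\label{3.4}
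\|V_t\|_\infty\le g\kappa^2
\end{equation}
for all $t\le g^2$. By \eqref{3.1}, duality and interpolation, \eqref{3.4} implies that
\begin{equation}\label{3.5}
\|R_t-R^0\|_{p\to p}\le\delta^2,\quad 1\le p\le\infty.
\end{equation}
For nonreal $z$ we shall use the notation
$$G=(H_t-z)^{-1},\quad U=GP,\quad \sG=PGP,\quad a(x)=\sG(x,x)-m,\quad
\Sigma=\cc\circ G-\sigma-m.$$
Let $S$ be the multiplier with symbol $(1-\chi(k))(|k|^2+1)/(|k|^2-1)$. It is bounded
on every $L^p$.

\begin{lemma}\label{param}
Assume \eqref{3.4} and let $|z-1|\le3\delta$. There is an operator $J$, with
$\|J-I\|_{p\to p}\lesssim\delta$ for $1\le p\le\infty$, so that
\begin{equation}\label{3.6}
u=J\bigl(Pu+SR_t(H_t-z)u\bigr),\quad u\in\operatorname{Dom}(H_t).
\end{equation}
If $z$ is not real, then
\begin{equation}\label{3.7}
U=J(\sG+SR_tP),\qquad \|G-J\sG J^\tp-F^0\|\lesssim\delta.
\end{equation}
If in addition $\|\sG\|_{1\to\infty}\lesssim1$, then
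\begin{equation}\label{3.8}
\|(\Sigma-a)Uf\|_2\lesssim\kappa^{-1}\bigl(\|Uf\|_2+\|Pf\|_2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\zeta=1+z$. Since $I=P+S(I-2R^0)$ and $R_t(H_t-z)=I-\zeta R_t$,
\begin{equation}\label{3.9}
u=Pu+SR_t(H_t-z)u+S(\zeta R_t-2R^0)u.
\end{equation}
The last operator is $O(\delta)$ on every $L^p$, so it can be absorbed, and we get
\eqref{3.6}. This gives the formula for $U$. Combining $G=J(PG+SR_t)$ with its
transpose gives $G=J\sG J^\tp+JPR_tSJ^\tp+JSR_t$. As $F^0=(I+P)SR^0$, we have
\eqref{3.7}.

By \eqref{2.2} and \eqref{3.7}, $\cc\circ G=\cc\circ\sG+\cc\circ F^0+O(\kappa^3\delta)$, and
$\|\Sigma-a\|\lesssim\kappa^3$. Bernstein's inequality gives
$|\sG(x,y)-\sG(x,x)|\lesssim|x-y|$, and hence
$\cc\circ\sG=\sG(x,x)\chi(D/\kappa)+O(\kappa^{-1})$. The kernel $F^0(x,0)$ is even and
$O(|x|^{-1})$, so the symbol of $\cc\circ F^0$ is $\sigma+O(\kappa^{-1})$ for $|k|\le3$.
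Thus $\|(\Sigma-a)\tP\|\lesssim\kappa^{-1}$. On the other hand, \eqref{3.9} shows that
$\|(I-\tP)Uf\|_2\lesssim\delta(\|Uf\|_2+\|Pf\|_2)$. Since
$\kappa^3\delta\le\kappa^{-1}$, we obtain \eqref{3.8}.
\end{proof}

We shall also use the resolvent identities
\begin{equation}\label{3.10}
I+\zeta G=(I-\zeta R_t)^{-1},\qquad G-M=(I+\zeta G)(R_t-R^0)(I+\zeta M),\qquad\zeta=1+z.
\end{equation}

\begin{lemma}\label{init}
If $t=0$ and $z=z_0$ is as in Lemma~\ref{free}, then
$$\|\sG-\sM\|_{1\to\infty}+\eta_0^{1/2}\|\sG-\sM\|_{1\to2}\lesssim\kappa^{-1/3}.$$
\end{lemma}

\begin{proof}
Let $w_x=(I+\zeta G)P(\cdot,x)$ and $w_x^0=(I+\zeta M)P(\cdot,x)$. Then
$w_x^0\in\mathcal L$, $\|w_x^0\|_2\lesssim\eta_0^{-1/2}$, and
$w_x=w_x^0+\zeta(I+\zeta M)\mathcal Rw_x$. As $M$ is $O(1)$ on $\mathcal L^\perp$, we get
$\|(I-\tP)w_x\|_2\lesssim\|\mathcal R\|\|w_x\|_2$. By \eqref{3.1} this implies
$\|\tP\mathcal Rw_x\|_2\lesssim g^2\kappa^{-1/3}\|w_x\|_2$. Since $\|M\|\lesssim g^{-2}$, it
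follows that $\|w_x-w_x^0\|_2\lesssim\kappa^{-1/3}\|w_x\|_2$. After absorbing, this gives
the $L^1\to L^2$ bound. The other bound follows from
$(\sG-\sM)(x,y)=(w_y^0,\tP\mathcal Rw_x)$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec4}

Let $T$ and $\tT$ be the operators with kernels $|\sG(x,y)|^2$ and $\sG(x,y)^2$. They
may be regarded as matrices of size $O(n)$. Put
$$\Psi(\eta)=\kappa^{-1/4}+(n\eta)^{-1/2}.$$

\begin{prop}\label{local}
Fix $\theta>0$. Let $H_0$ be admissible and $g^2/2\le t_1\le g^2$. Then, at time $t_1$
and simultaneously for all $z=e+i\eta$ with $|e-1|\le\delta$ and
$n^{-1+\theta}\le\eta\le\delta^2$,
\begin{equation}\label{4.1}
\|\sG-\sM(z+t_1m)\|_{1\to\infty}\prec\Psi(\eta),\qquad
\|\sG\|_{1\to4}^4\prec\Psi(\eta)^2/\eta,
\end{equation}
and
\begin{equation}\label{4.2}
\|T_\perp\|+\|\tT\|\prec\Psi(\eta)^{1/2}/\eta+\la.
\end{equation}
\end{prop}

\begin{proof}
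All these quantities are Lipschitz in $z$ with constant $n^C$, so we may fix $z$. We
evaluate the resolvent of $H_t$ at $z_t=z+(t_1-t)m$, and write $\sM=\sM(z_0)$ and
$$\eta_t=\Im z_t=\eta+\frac{t_1-t}{4\pi},\qquad \Psi_t=\Psi(\eta_t),\qquad
\mathcal Y_t=\Psi_t^{1/2}\eta_t^{-1/4}.$$
Both $\Psi_t$ and $\mathcal Y_t$ increase with $t$, $\mathcal Y_t\ge1$, and
$\int_0^{t_1}dt/\eta_t\lesssim\log n$. It\^o's formula gives
\begin{equation}\label{4.3}
d\sG=-\sum_\alpha U^\tp\varphi_\alpha U\,d\beta_\alpha+U^\tp\Sigma U\,dt.
\end{equation}

Fix any $\nu>0$ so small that $n^{100\nu}\Psi_{t_1}\le1$. We stop the flow as soon as
\eqref{3.4} or one of the following inequalities fails:
\begin{align}
\|\sG-\sM\|_{1\to\infty}&\le n^{3\nu}\Psi_t,\label{4.4}\\
\|T_\perp-\Theta_t\|+\|\tT\|&\le n^{2\nu}\Psi_t^{1/2}/\eta_t,\label{4.5}\\
\|\sG\|_{1\to4}&\le n^\nu\mathcal Y_t.\label{4.6}
\end{align}
By Lemmas~\ref{free} and \ref{init}, Schur's test and H\"older's inequality, these hold
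at $t=0$ with constants in place of the powers of $n$. We shall show that, with
overwhelming probability, each of them holds up to the stopping time with a smaller
power of $n$. By continuity the flow then reaches $t_1$, and the proposition follows
since $\nu$ is arbitrary.

Let $u_y=U(\cdot,y)$ and $v_y=\sG(\cdot,y)=Pu_y$. We first collect some bounds that are
valid before the stopping time. Since $G^*G=\Im G/\eta_t$,
\begin{equation}\label{4.7}
\|u_y\|_2^2=\Im\sG(y,y)/\eta_t=\bigl(\tfrac1{4\pi}+O(n^{3\nu}\Psi_t)\bigr)/\eta_t.
\end{equation}
By \eqref{3.7}, $U-\sG=(J-I)\sG+JSR_tP$. Recalling that $\eta_t\le2\delta^2$, we deduce
the following.
\begin{itemize}
\item The rows and columns of $U$ and of $\sG$ have $L^2$ norm $O(\eta_t^{-1/2})$ and $L^4$
norm $O(n^\nu\mathcal Y_t)$.
\item The rows and columns of $U-\sG$ have $L^2$ norm $O(\delta\eta_t^{-1/2})$.
\end{itemize}
Interpolating with $\|U\|\le1/\eta_t$, and using \eqref{3.8}, we also have
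\begin{equation}\label{4.8}
\|U^\tp\|_{2\to4}+\|\sG\|_{2\to4}\lesssim\eta_t^{-3/4},\qquad
\|\Sigma u_y-av_y\|_2\lesssim\kappa^{-1}\eta_t^{-1/2}.
\end{equation}
In particular $\|\Sigma u_y\|_2\lesssim n^{3\nu}\Psi_t\eta_t^{-1/2}$. By Bessel's inequality,
the quadratic variation of $\sG(x,y)$ grows at a rate of at most
$q_t(x,y)=\|u_xu_y\|_2^2$.

\medskip\noindent\emph{Step 1: the pointwise bound.}
We have $q_t\lesssim n^{4\nu}\Psi_t^2/\eta_t$. So the martingale part of $\sG(x,y)$ is
$\prec n^{2\nu}\Psi_t$. By \eqref{4.8}, the drift of $a(x)$ is
$(\tT a)(x)+O(\kappa^{-1}/\eta_t)$. Hence
$$\Bigl\|a_t-\int_0^t\tT_sa_s\,ds\Bigr\|_\infty\prec n^{2\nu}\Psi_t.$$
Let $p=2/\nu$. Interpolating \eqref{4.5} with $\|\tT\|_{\infty\to\infty}\lesssim1/\eta_t$ gives
$\|\tT\|_{p\to p}\le n^{-c}/\eta_t$ for some $c>0$. So Gronwall's inequality in $L^p$
yields
$$\|a_t\|_\infty\lesssim\|a_t\|_p\prec n^{5\nu/2}\Psi_t.$$
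The drift of any entry $\sG(x,y)$ is $O((\|a\|_\infty+\kappa^{-1})/\eta_t)$. Therefore
$\|\sG-\sM\|_{1\to\infty}\prec n^{5\nu/2}\Psi_t$, which improves \eqref{4.4}.

\medskip\noindent\emph{Step 2: the squared kernels.}
The It\^o correction in $dT(x,y)$ is $\|\chi(D/\kappa)^{1/2}(u_xu_y)\|_2^2\,dt$. If we
replace $u_xu_y$ by $v_xv_y$, which has frequencies $|k|\le6$, this becomes
$T^2(x,y)\,dt$. We have
$$\int\bigl(\|u_xu_y\|_2^2+\|v_xv_y\|_2^2\bigr)dy\lesssim\eta_t^{-2},\qquad
\int\|u_xu_y-v_xv_y\|_2^2\,dy\lesssim\delta^2\eta_t^{-2}.$$
So by Schur's test the replacement costs $O(\delta\eta_t^{-2})$ in norm. The remaining
drift has kernel $2\Re[\overline{\sG(x,y)}(U^\tp\Sigma U)(x,y)]$. Its norm is at most
$2\sup_y\|v_y\|_2\|U^\tp\Sigma u_y\|_2\lesssim n^{3\nu}\Psi_t\eta_t^{-2}$.

The martingale part is $-2\Re\sum_\alpha A_\alpha\,d\beta_\alpha$, with the real part taken
entrywise. Here $A_\alpha=\int\varphi_\alpha(w)D_w\overline\sG D_w\,dw$, and $D_w$ is
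multiplication by the row $U(w,\cdot)$. By H\"older's inequality and \eqref{4.8},
$\|D_w\overline\sG\|\lesssim n^\nu\mathcal Y_t\eta_t^{-3/4}$. Bessel's inequality then gives
$$\sum_\alpha\|A_\alpha f\|_2^2\le\sup_w\|D_w\overline\sG\|^2\int\|D_wf\|_2^2\,dw
\lesssim n^{2\nu}\Psi_t\eta_t^{-3}\|f\|_2^2,$$
and likewise for the adjoints. By Lemma~\ref{mart} we conclude that
\begin{equation}\label{4.9}
\Bigl\|T_t-T^0-\int_0^tT_s^2\,ds\Bigr\|\prec n^\nu\Psi_t^{1/2}/\eta_t.
\end{equation}
The same argument without complex conjugates proves \eqref{4.9} for $\tT$.

Next, $(T1)(x)=\|v_x\|_2^2$ is constant up to $O(n^{3\nu}\Psi_t/\eta_t)$, by \eqref{4.7}.
Thus, if $\Pi_0$ is the projection onto constants,
\begin{equation}\label{4.10}
\|T-T_\perp-\Pi_0T\Pi_0\|\lesssim n^{3\nu}\Psi_t/\eta_t.
\end{equation}
So \eqref{4.9} also holds for $T_\perp$. Since $\partial_t\Theta_t=\Theta_t^2$, the quantity
$h_t=\|T_\perp-\Theta_t\|$ satisfies, for any $\e>0$ and with overwhelming probability,
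\begin{equation}\label{4.11}
h_t\le n^{\nu+\e}\Psi_t^{1/2}/\eta_t+\int_0^t\bigl(2\|\Theta_s\|+h_s\bigr)h_s\,ds.
\end{equation}
By \eqref{2.5} and \eqref{4.5}, $\int(2\|\Theta_s\|+h_s)\,ds\lesssim1$. Gronwall's inequality
gives $h_t\prec n^\nu\Psi_t^{1/2}/\eta_t$. The same bound for $\|\tT\|$ follows in the same
way from \eqref{2.4} and \eqref{4.9}. This improves \eqref{4.5}.

\medskip\noindent\emph{Step 3: absorption in $L^4$.}
The function $q_t(\cdot,y)$ is the image of $f=|u_y|^2$ under the kernel $|U(w,x)|^2$,
which differs from $T$ by $O(\delta/\eta_t)$ in norm. We have $\|f\|_1\lesssim1/\eta_t$ and
$\|f\|_2\lesssim n^{2\nu}\mathcal Y_t^2$. Using \eqref{4.5} and \eqref{4.10}, we split $T$ into a
small operator, $\Theta_t$, and $\Pi_0T\Pi_0$. We estimate the last two from $L^1$ to
$L^2$ and obtain
\begin{equation}\label{4.12}
\eta_t\|q_t(\cdot,y)\|_2\lesssim n^{2\nu}\Psi_t^{1/2}\cdot n^{2\nu}\mathcal Y_t^2
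+1+n^{-1/2}\eta_t^{-1}\lesssim\mathcal Y_t^2.
\end{equation}
Now apply Lemma~\ref{mart} at each grid point, noting that $q_t(\cdot,y)$ has
frequencies $|k|\le6$. By Minkowski's inequality, the martingale part of $v_y$ has
$L^4$ norm
$$\prec1+\Bigl(\int_0^t\|q_s(\cdot,y)\|_2\,ds\Bigr)^{1/2}\prec\mathcal Y_t.$$
By \eqref{4.8}, the drift contributes
$\lesssim\int_0^tn^{3\nu}\Psi_s\eta_s^{-5/4}ds\lesssim\mathcal Y_t$. Hence
$\|\sG\|_{1\to4}\prec\mathcal Y_t$, which improves \eqref{4.6} and finishes the proof.
\end{proof}

\begin{corollary}\label{cor4}
In the setting of Proposition~\ref{local}, the following hold with overwhelming
probability. If $|e-1|\le\delta$ and $n^{-1+\theta}\le\eta\le1$, then
\begin{equation}\label{4.13}
\sup_x\,(P|G(e+i\eta)|P)(x,x)+\|\cc_1\circ|G(e+i\eta)|\|\lesssim\log n.
\end{equation}
If $I\subset[1-\delta,1+\delta]$ is an interval with $|I|\ge n^{-1+\theta}$, then
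\begin{equation}\label{4.14}
\|\mathbf 1_I(H_{t_1})\|_{2\to\infty}^2\lesssim|I|,\qquad
\operatorname{rank}\mathbf 1_I(H_{t_1})\lesssim n|I|.
\end{equation}
Also, every normalized eigenfunction $\psi$ with eigenvalue in $[1-\delta,1+\delta]$
satisfies
\begin{equation}\label{4.15}
\|\psi\|_\infty\prec n^{-1/2},\quad \|\psi-P\psi\|_\infty\prec\delta n^{-1/2},\quad
\|\psi-P\psi\|_2\lesssim\|(I-2R^0)\psi\|_2\lesssim\delta.
\end{equation}
\end{corollary}

\begin{proof}
We first claim that $\Im\sG(x,x)+\|\cc_1\circ\Im G\|\lesssim1$. For $\eta\le\delta^2$ this
follows from \eqref{4.1}, \eqref{3.7} and \eqref{2.2}. For $\eta\ge\delta^2$, \eqref{3.5} and
\eqref{3.10} give $\|Gf\|_2\lesssim\|Mf\|_2+\|f\|_2$. So $\Im G\lesssim\Im M+1$ as operators,
and $\Im M$ has a bounded kernel by \eqref{2.3}. The claim implies \eqref{4.13}, because
$$|G(e+i\eta)|\lesssim1+\sum_{j\ge0,\ 2^j\eta\le1}\Im G(e+i2^j\eta).$$

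The claim also gives $\|P\mathbf 1_I(H_{t_1})\|_{2\to\infty}^2\lesssim|I|$. By \eqref{3.6}, each
eigenfunction satisfies $\psi=JP\psi$, and so $A=\|\mathbf 1_I(H_{t_1})\|_{2\to\infty}$ is
finite. Applying \eqref{3.6} with $z=1$ to functions in the range of the projection
yields $A\le C|I|^{1/2}+C\delta A$. This proves \eqref{4.14}. Since $\theta$ is arbitrary,
\eqref{4.15} follows from \eqref{4.14}, $\psi=JP\psi$ and \eqref{3.5}.
\end{proof}

We can now prove Theorem~\ref{thm1}. Use Proposition~\ref{propUV} and \eqref{4.14} with
$t_1=g^2$ for integer $\la$, and apply the Borel--Cantelli lemma. A frequency interval
of length $s$ near $\la$ corresponds to $|I|\approx s/\la$, and undoing the dilation
multiplies $L^2\to L^\infty$ norms by $n^{1/2}$. This gives \eqref{1.2} for large $\la$,
and taking $s=\la^{-2+\e}$ gives \eqref{1.3} for large $j$. The finitely many remaining
eigenfunctions are bounded. Indeed, at one large scale each of them solves
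$\psi=\zeta R^0\psi+\zeta(R_{t_1}-R^0)\psi$ with $|\zeta|\le2$ and $R^0\psi\in L^\infty$, and the
last term can be absorbed by \eqref{3.5}. \qed

\section{Second and fourth moments of eigenfunctions}\label{sec5}

In this section $H_0$ is admissible and $K=\kappa^{1/6}$. Thus
$\Psi(\eta)\lesssim K^{-1/2}$ if $\eta\gtrsim K/n$, and $\Psi(\eta)\lesssim K^{-3/2}$ if
$\eta\gtrsim K^3/n$.

\subsection{A weight}

Fix $t\in[g^2/2,g^2]$, $|e-1|\le\delta/2$ and $K/2n\le\eta\le2K^3/n$. Take heights
$\eta=h_0\le h_1\le\dots\le h_L$ with $L\lesssim\log n$, $h_{j+1}\le2h_j$ and
$\delta^2/8\le h_L\le\delta^2/2$. We call the points $e\pm ih_j$ \emph{nodes}. On $\mathcal L$,
define
\begin{equation}\label{5.1}
W=\delta^{-2}\tP+\sum_{j=0}^L\Im\sG(e+ih_j),\qquad \|B\|_W=\|W^{1/2}BW^{1/2}\|_{HS}.
\end{equation}
The operator $W$ is real and positive definite. By the spectral theorem and
\eqref{4.1},
\begin{equation}\label{5.2}
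P|G(z)|P\lesssim W\ \text{ at every node},\qquad \tr W^2\prec n/\eta.
\end{equation}

\begin{lemma}\label{weight}
Simultaneously for all functions $b$ of mean zero, viewed as multiplication operators,
\begin{equation}\label{5.3}
\|b\|_W^2\prec K^{-1/4}\eta^{-1}\|b\|_2^2.
\end{equation}
Simultaneously for all operators $B$ on $\mathcal L$ and all nodes $z,z'$, the kernel of
$Q=U(z)BU(z')^\tp$ satisfies
\begin{multline}\label{5.4}
\int|Q(x,x)|^2dx+\iint|\cc(x-y)|\,|Q(x,y)|^2dx\,dy\\
\prec K^{-1/4}\eta^{-1}\|B\|_W^2+n^{-1}|\tr BPG(z)G(z')P|^2.
\end{multline}
\end{lemma}

\begin{proof}
Let $W_j=\Im\sG(e+ih_j)$, and expand $\|b\|_W^2=\tr(\bar bWbW)$. Let $i\le j$. If
$h_j\ge\la^{-2}$, then
$\tr(\bar bW_ibW_j)\le\|W_j\|\sup_xW_i(x,x)\|b\|_2^2\lesssim\la^2\|b\|_2^2$. The terms
involving $\delta^{-2}\tP$ obey the same bound, and $\la^2\le K^{-1/4}/\eta$. If
$h_j\le\la^{-2}$, we use $h_iW_i\le h_jW_j$. The kernel $W_j(x,y)^2$ is
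$\frac12(T-\Re\tT)$, so \eqref{4.2} gives
$\tr(\bar bW_ibW_j)\prec\Psi(h_j)^{1/2}h_i^{-1}\|b\|_2^2$. This proves \eqref{5.3}.

Put $A=\sG(z)W^{-1/2}$ and $\widetilde A=U(z)W^{-1/2}$, and define $A'$ and $\widetilde A'$
in the same way from $z'$. By \eqref{5.2}, $A$ equals $P|G|^{1/2}$ times an operator of
norm $O(1)$. Hence, by \eqref{5.2}, \eqref{4.13} and \eqref{3.7},
\begin{gather*}
\|W^{-1/2}A\|\lesssim1,\qquad \|A\|_{2\to\infty}+\eta^{1/2}\|A\|\prec1,\\
\|\widetilde A-A\|_{2\to\infty}+\eta^{1/2}\|\widetilde A-A\|\prec\delta.
\end{gather*}
Let $B_1=W^{1/2}BW^{1/2}$, so that $Q=\widetilde AB_1\widetilde A'^\tp$, and let
$f(x)=(AB_1A'^\tp)(x,x)$. For any $A_1,A_2$ and $w$, the Cauchy--Schwarz inequality gives
$$\|(A_1B_1A_2^\tp)(x,x+w)\|_{L^2_x}\le\|A_1\|_{2\to\infty}\|A_2\|\,\|B_1\|_{HS}.$$
On $\mathcal L$, translation by $w$ differs from the identity by $O(|w|)$. Therefore
\begin{equation}\label{5.5}
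\|Q(x,x+w)-f(x)\|_{L^2_x}\prec(\delta+|w|)\,\eta^{-1/2}\|B\|_W.
\end{equation}
If $b$ has mean zero, then
$|\int bf|\le\|A'^\tp bA\|_{HS}\|B\|_W\lesssim\|b\|_W\|B\|_W$. So by \eqref{5.3},
$$\|f\|_2^2\prec K^{-1/4}\eta^{-1}\|B\|_W^2+n^{-1}\Bigl|\int f\Bigr|^2.$$
By \eqref{5.5} with $w=0$, we may replace $\int f$ here by $\tr Q=\tr BPG(z)G(z')P$.
Now \eqref{5.4} follows from \eqref{5.5}, since $\int|\cc(w)||w|^2dw\lesssim\kappa^{-2}$.
\end{proof}

To bound the last term in \eqref{5.4} we shall use that $PG(z)G(z')P$ is a divided
difference of $\sG$. Suppose that $F$ is holomorphic off the real axis, that
$F(\bar z)=\overline{F(z)}$, and that $|F|\le\Lambda$ within distance $\eta/2$ of the segment
containing the upper nodes. Then, by Cauchy's estimate,
\begin{equation}\label{5.6}
\Bigl|\frac{F(z)-F(z')}{z-z'}\Bigr|\lesssim\frac\Lambda\eta\quad\text{for all nodes }z,z',
\end{equation}
where the quotient means $F'(z)$ if $z=z'$.

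We now let the weight evolve. Fix $t_1\in[3g^2/4,g^2]$ and $|e-1|\le\delta/4$, and put
$t_0=t_1-K^3/n$. For $t_0\le t\le t_1$, let $W_t$ be the weight whose upper nodes are
$e+i2^jK/n+(t_1-t)m$. Its lowest height is $\eta_t=K/n+(t_1-t)/4\pi$. By \eqref{4.3},
$$dW_t=-\sum_\alpha W^\alpha d\beta_\alpha+W'dt,\qquad
W^\alpha=\sum\Im(U^\tp\varphi_\alpha U),\quad W'=\sum\Im(U^\tp\Sigma U),$$
where the last two sums run over the upper nodes. For real $f\in\mathcal L$ we have
$\|Uf\|_2^2+\|f\|_2^2\lesssim\eta_t^{-1}(f,Wf)$. So by \eqref{3.8} and \eqref{4.1},
\begin{equation}\label{5.7}
\|W^{-1/2}W'W^{-1/2}\|\prec K^{-1/2}\eta_t^{-1}.
\end{equation}
If $B$ is symmetric and $Q$ is as in the lemma, then
$$\sum_\alpha\tr\bigl(BU(z)^\tp\varphi_\alpha U(z)BU(z')^\tp\varphi_\alpha U(z')\bigr)
=\iint\cc(x-y)Q(x,y)^2\,dx\,dy.$$
Consequently, for real symmetric $B$,
\begin{equation}\label{5.8}
\Bigl|\sum_\alpha\tr(BW^\alpha BW^\alpha)\Bigr|\prec K^{-1/4}\eta_t^{-1}\|B\|_W^2
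+n^{-1}\sum_{z,z'}|\tr BPG(z)G(z')P|^2.
\end{equation}
All the quantities below are deterministically $O(n^C)$. So exceptional events make a
negligible contribution to expectations and to time integrals.

\subsection{Proof of Theorem~\ref{thm2}}

By density it suffices to treat the symbols
$e^{2\pi i\ell\cdot x}\phi(k/|k|)$, where $\ell\in\Z^3$, $\phi$ is a spherical harmonic, and
the two factors are not both constant. These have average zero. We rescale, and extend
$\phi$ from $S^2$ to a smooth function supported in $|k|\le2$. By \eqref{4.15}, this and
the replacement of $\psi$ by $P\psi$ change the matrix elements by $O(\delta)$. Let $B$ be
the real or imaginary part of the symmetrized kernel of
$e^{2\pi i\ell\cdot x/\la}\phi(D)$. It is a real symmetric operator on $\mathcal L$, with
$\sup_x\int|B(x,y)|\,dy\lesssim1$. We shall show that
\begin{equation}\label{5.9}
|(P\psi,BP\psi)|\prec K^{-1/8}
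\end{equation}
for all real normalized eigenfunctions of $H_{t_1}$ with eigenvalue within $K/n$ of $e$.
The theorem then follows from a union bound over $e$, Proposition~\ref{propUV} and the
Borel--Cantelli lemma.

By \eqref{2.3}, $n^{-1}\tr B\sM=\mu+O(\delta)$, where $\mu$ does not depend on $z$. It is
real because the symbol has average zero. By \eqref{4.1},
$F(z)=n^{-1}\tr B\sG(z)-\mu$ satisfies $|F|\prec\Psi$. We claim that, at each time
$t\in[t_0,t_1]$,
\begin{equation}\label{5.10}
|F(z)|\prec K^{-5/8},\quad\text{if }\ |\Re z-1|\le\delta/3,\ \ K/2n\le\Im z\le\delta^2.
\end{equation}
This is clear if $\Im z\gtrsim K^3/n$. Otherwise we follow \eqref{4.3} along the
characteristic that ends at $z$, starting at time $t-K^3/n$. Let $\eta$ be the current
height and $f(x)=(UBU^\tp)(x,x)$. By \eqref{5.4}, \eqref{5.2} and \eqref{5.6},
$$\|f\|_2^2\prec K^{-1/4}n\eta^{-2}.$$
The quadratic variation of $F$ grows at a rate of at most $n^{-2}\|f\|_2^2$, and this
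integrates to $\prec K^{-5/4}$. By \eqref{3.8}, the drift of $F$ is
$n^{-1}\int af+O(\kappa^{-1}/\eta)\prec K^{-5/8}/\eta$. This proves \eqref{5.10}.

Now let $Z_t=\|B\|_{W_t}^2=\tr(BW_tBW_t)$. By \eqref{5.6}--\eqref{5.8} and \eqref{5.10}, its
drift is
$$\prec K^{-1/4}\eta_t^{-1}Z_t+nK^{-5/4}\eta_t^{-2}.$$
Its quadratic variation grows at the rate $4\sum_\alpha|\tr(BWB\,W^\alpha)|^2$. We bound
this by Bessel's inequality and \eqref{5.4} for the operator $BWB\ge0$. Since
$\|BWB\|_W\le Z_t$ and $|\tr(BWB\,PG^2P)|\le Z_t/\eta_t$, the rate is
$\prec K^{-1/4}\eta_t^{-1}Z_t^2$. So for any fixed $p\ge2$ and $\e>0$, It\^o's formula shows
that $w(t)=(1+\E Z_t^p)^{1/p}$ satisfies
$$w'\le n^\e\bigl(K^{-1/4}\eta_t^{-1}w+nK^{-5/4}\eta_t^{-2}\bigr).$$
By \eqref{5.2}, $Z_{t_0}\prec n^2K^{-3}$. Hence $Z_{t_1}\prec n^2K^{-9/4}$. On the other
hand $W_{t_1}\ge(n/2K)\,P\psi\otimes P\psi$, so that
$Z_{t_1}\ge(n/2K)^2(P\psi,BP\psi)^2$. This gives \eqref{5.9}. \qed

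\subsection{Gaussian fourth moments}

Consider the symmetric four-linear form on $\mathcal L$ given by
$$\tau(f_1,f_2,f_3,f_4)=\int f_1f_2f_3f_4
-\frac1n\bigl[(f_1,f_2)(f_3,f_4)+(f_1,f_3)(f_2,f_4)+(f_1,f_4)(f_2,f_3)\bigr].$$
Let $\psi_j$ be a real orthonormal eigenbasis of $H_{t_1}$, and put
$$\mathcal D(e,K')=\sum n^2\,\tau(P\psi_i,P\psi_j,P\psi_k,P\psi_l)^2,$$
where the sum is over all quadruples whose eigenvalues lie within $K'/n$ of $e$.

\begin{prop}\label{prop4}
Let $t_1\in[3g^2/4,g^2]$, $|e-1|\le\delta/4$ and $1\le K'\le K$. Then, for every $\e>0$ and
large $\la$,
\begin{equation}\label{5.11}
\E\min\bigl(1,\mathcal D(e,K')\bigr)\le n^\e K'K^{-1/4}.
\end{equation}
\end{prop}

\begin{proof}
Regard $\tau$ as a real tensor and put $Z_t=\langle\tau,W_t^{\otimes4}\tau\rangle$. By the
triangle and Cauchy--Schwarz inequalities and \eqref{4.1},
\begin{equation}\label{5.12}
Z_{t_0}\lesssim\iint W_{t_0}(x,y)^4\,dx\,dy\prec n^2K^{-6}+n\delta^{-8}\lesssim n^2K^{-6}.
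\end{equation}
Write $W=\sum_kf_k\otimes f_k$ with real $f_k$, and let $B^{kl}$ be the operator with
bilinear form $\tau(\cdot,\cdot,f_k,f_l)$. Then $Z_t=\sum_{k,l}\|B^{kl}\|_W^2$, and the drift of
$Z_t$ is
$$4\langle\tau,(W'\otimes W^{\otimes3})\tau\rangle
+6\sum_{k,l}\sum_\alpha\tr(B^{kl}W^\alpha B^{kl}W^\alpha).$$
We apply \eqref{5.7} and \eqref{5.8}. It remains to bound the traces with
$\mathcal Q=PG(z)G(z')P$. The definition of $\tau$ gives
$$\tr B^{kl}\mathcal Q=\bigl(f_k,(b-\tfrac2n\mathcal Q)f_l\bigr),\qquad
b(x)=\mathcal Q(x,x)-n^{-1}\tr\mathcal Q.$$
The function $b$ has mean zero. It is a divided difference of
$\sG(x,x)-n^{-1}\tr\sG$, so $\|b\|_\infty\prec K^{-1/2}/\eta_t$ by \eqref{4.1} and \eqref{5.6}.
Using \eqref{5.3}, \eqref{5.2} and $\|\mathcal Q\|\le\eta_t^{-2}$, we get
$$\frac1n\sum_{k,l}|\tr B^{kl}\mathcal Q|^2=\frac1n\bigl\|b-\tfrac2n\mathcal Q\bigr\|_W^2
\prec K^{-5/4}\eta_t^{-3}+n^{-2}\eta_t^{-5}\lesssim K^{-5/4}\eta_t^{-3}.$$
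Therefore
$$\frac d{dt}\E Z_t\le n^\e\bigl(K^{-1/4}\eta_t^{-1}\E Z_t+K^{-5/4}\eta_t^{-3}\bigr).$$
Together with \eqref{5.12} this gives $\E Z_{t_1}\lesssim n^{2+\e}K^{-13/4}$. Also
$W_{t_1}\ge(n/2K)\sum P\psi_j\otimes P\psi_j$, summed over the eigenvalues within $K/n$ of
$e$. Hence
\begin{equation}\label{5.13}
\E\,\mathcal D(e,K)\lesssim K^4n^{-2}\,\E Z_{t_1}\lesssim n^\e K^{3/4}.
\end{equation}

The interval of radius $K/n$ about $e$ contains $\gtrsim K/K'$ disjoint intervals of
radius $K'/n$. By \eqref{5.13}, one of their centers $e'$ has
$\E\,\mathcal D(e',K')\lesssim n^\e K'K^{-1/4}$. The constant mode of $V_{t_1}$ is a Gaussian
variable with standard deviation $\approx\la^{-2}$. It is independent of the other
modes, and it translates the spectrum without changing the eigenfunctions. So the laws
of $\mathcal D(e,K')$ and $\mathcal D(e',K')$ differ in total variation by
$O(\la^2|e-e'|)=O(K/\la)$. This proves \eqref{5.11}.
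\end{proof}

\section{Eigenvalue statistics}\label{sec6}

We shall split off a very small independent piece of the noise. By
Proposition~\ref{prop4}, it acts on nearby eigenfunctions like a GOE matrix.

Let $N$ be any integer with $\frac12K^{1/100}\le N\le K^{1/100}$, and put $r=N^{1/100}$ and
$t_1=g^2-r/n$. We realize $\xi_1$ as a sum of three independent fields,
$$\xi_1=V_{t_1}+(r/n)^{1/2}\xi'+(r/n)^{1/2}\xi'',$$
where $\xi'$ has density $\chi(k/3)$ and $\xi''$ has density $\chi(k/\kappa)-\chi(k/3)$. With
overwhelming probability the last term is bounded by $g^2/\kappa$, so
Proposition~\ref{propUV} allows us to include it in $H_0$. Then
\begin{equation}\label{6.1}
n(H^\la-1)=n(H_{t_1}-e)+A,\qquad A=(rn)^{1/2}\xi',\qquad e=1-d+\sigma t_1.
\end{equation}

Outside an event of probability $O(1/N)$, we have $\mathcal D(e,N^3)\le N^{-20}$, and the
conclusions of \S\ref{sec4} hold with $n^\theta\le r^{1/2}$. We fix such an $H_{t_1}$. In this
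section $\prec$ refers to the randomness of $\xi'$ and hides factors $n^\e$, with a fixed
$\e$ so small that they are all below $r^{1/10}$.

Let $\mathcal I$ be the set of indices whose eigenvalues lie within $N^3/n$ of $e$, and
let $A_{ij}=(\psi_i,A\psi_j)$. Then
$\E A_{ij}A_{kl}=rn(\psi_i\psi_j,\chi(D/3)(\psi_k\psi_l))$. The multiplier $\chi(D/3)$ fixes
$(P\psi_k)(P\psi_l)$. So by \eqref{4.15}, for indices in $\mathcal I$,
\begin{equation}\label{6.2}
\E A_{ij}A_{kl}=r\bigl(\delta_{ij}\delta_{kl}+\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}
+\epsilon_{ijkl}\bigr),\qquad \sum\epsilon_{ijkl}^2\lesssim N^{-20}.
\end{equation}
The main term is the covariance of $\sqrt r(\mathsf W+\mathsf gI)$, where $\mathsf W$ is a GOE
matrix with $\E\mathsf W_{ij}^2=1+\delta_{ij}$ and $\mathsf g$ is an independent standard Gaussian.
In the coordinates $i\le j$ this covariance is at least $r$ times the identity. The
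formula for the relative entropy of two Gaussian laws and Pinsker's inequality
therefore give
\begin{equation}\label{6.3}
d_{TV}\bigl((A_{ij})_{i,j\in\mathcal I},\ \sqrt r(\mathsf W+\mathsf gI)\bigr)\lesssim N^{-10}.
\end{equation}

\subsection{Reduction to finite matrices}

For $\ell=0,\dots,N-1$ let
$$h=h_\ell=n(H_{t_1}-e)-3N\ell,\qquad \Pi=\Pi_\ell=\mathbf 1_{[-N,N]}(h).$$
These projections correspond to disjoint subsets of $\mathcal I$. We denote the
eigenvalues of $h$ by $x_j$.

\begin{lemma}\label{fesh}
There is a real number $\omega=\omega_\ell$, depending only on $H_{t_1}$ and $\ell$, with
$|\omega|\le r^{3/2}$ and the following property. For each $f\in C_0^\infty(\R)$, with
overwhelming probability,
$$\tr f(h+A)=\tr f\bigl(\Pi(h+A)\Pi-\omega\bigr)+O(N^{-1/10}),$$
where the second trace is taken over the range of $\Pi$, and $h+A$ has $O(r^2)$
eigenvalues in $[-r^2/2,r^2/2]$.
\end{lemma}

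\begin{proof}
For $w\in\{r^2,N\}$ let $b_w=(|h|+w)^{-1/2}$. By \eqref{4.13},
\begin{equation}\label{6.4}
\|\E Ab_w^2A\|=rn\|\cc_1\circ b_w^2\|\prec r.
\end{equation}
We claim that, for $|x_i|\le N$,
\begin{equation}\label{6.5}
\|b_wAb_w\|\prec(r/w)^{1/2},\qquad \|b_NA\psi_i\|_2\prec r^{1/2}.
\end{equation}
The second bound follows from \eqref{6.4} by Gaussian concentration. The subspace where
$H_{t_1}\le2$ has dimension $O(n)$ by \eqref{3.5}, and the compression of $b_wAb_w$ to it is
handled by \eqref{6.4} and Lemma~\ref{mart}. On its complement $b_w\lesssim n^{-1/2}$, and we
use $\|A\|\prec(rn)^{1/2}$. This proves \eqref{6.5}.

Let $h_o$ and $A_o$ be the compressions to the range of $I-\Pi$. For real
$|x|\le r^2$, \eqref{6.5} shows that $|h_o|^{-1/2}(A_o-x)|h_o|^{-1/2}$ has norm
$\prec(r/N)^{1/2}$. So $h_o+A_o-x$ is invertible, and for $|x_i|,|x_k|\le N$ the entries
$$\mathcal F_{ik}(x)=\bigl(A\psi_i,(h_o+A_o-x)^{-1}A\psi_k\bigr)$$
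differ from $(A\psi_i,h_o^{-1}A\psi_k)$ by $\prec r^{3/2}N^{-1/2}$. The latter is a quadratic
form in Gaussian variables. By Bessel's inequality, its variance is at most
$$2rn\|\psi_i\|_\infty^2\,\E\|h_o^{-1}A\psi_k\|_2^2\prec r^2/N.$$
By hypercontractivity it is within $\prec rN^{-1/2}$ of its mean.

To compute the mean, we write
$$h_o^{-1}=\Re(h-i\sqrt N)^{-1}-\Pi\Re(h-i\sqrt N)^{-1}+\varrho(h),\qquad
|\varrho(h)|\lesssim N^{-1}b_N^2.$$
The last term contributes $\prec r/N$, by \eqref{6.4}. By \eqref{6.2}, the second
contributes
$$-r\delta_{ik}\sum_{|x_j|\le N}\frac{x_j}{x_j^2+N}+O(rN^{-1/2}),$$
and the sum is $O(\log n)$ by \eqref{4.14}. The first contributes
$r\Re(\psi_i,(\cc_1\circ G)\psi_k)$, with $G$ taken at height $\sqrt N/n$. By \eqref{3.7},
\eqref{4.1}, \eqref{2.2} and \eqref{2.3}, $\cc_1\circ G$ is within $\prec N^{-1/4}$ in norm of
the multiplier whose symbol is the Fourier transform on $\R^3$ of $e^{i|x|}/4\pi|x|$ times
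the Euclidean kernel of $\chi(D/3)$. This symbol is a bounded Lipschitz function
$\sigma_1(|k|)$. By \eqref{4.15}, $\|(\sigma_1(|D|)-\sigma_1(1))\psi_k\|_2\lesssim\delta$. Altogether
$$|\mathcal F_{ik}(x)-\omega\delta_{ik}|\prec rN^{-1/4},\qquad|\omega|\prec r,$$
uniformly for $|x|\le r^2$.

Let $b$ be the restriction of $b_{r^2}$ to the range of $\Pi$. Then $\tr b^2\lesssim\log n$,
and hence
\begin{equation}\label{6.6}
\|b(\mathcal F(x)-\omega)b\|_{HS}\le\vartheta=N^{-1/5}.
\end{equation}
Let $\mathcal N(x)$ and $\mathcal N_s(x)$ count the eigenvalues below $x$ of $h+A$ and of
$\mathcal M_s=\Pi(h+A)\Pi-\omega+sb^{-2}$. The number $j_0$ of negative eigenvalues of
$h_o+A_o-x$ does not depend on $x\in[-r^2,r^2]$. The inertia formula for Schur
complements and \eqref{6.6} give
\begin{equation}\label{6.7}
\mathcal N_\vartheta(x)\le\mathcal N(x)-j_0\le\mathcal N_{-\vartheta}(x),\qquad|x|\le r^2.
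\end{equation}

Suppose that $\mathcal M_su=\mu u$, with $\|u\|_2=1$, $|s|\le\vartheta$ and $|\mu|\le r^2$. Then
$$2^{-1/2}\|b^{-1}u\|_2\le\|b(h-ir^2)u\|_2\le\bigl(\|bAb\|+\vartheta\bigr)\|b^{-1}u\|_2+3r.$$
Absorbing the first term on the right, we get $(u,b^{-2}u)\lesssim r^2$. This has two
consequences. The eigenvalues of $\mathcal M_s$ in $[-r^2,r^2]$ move with speed $O(r^2)$ as
$s$ varies. Also, there are only $O(r^2)$ of them, since each $u$ has at least half of
its mass in the subspace $|h|\le Cr^2$, which has dimension $O(r^2)$. So by \eqref{6.7},
$\mathcal N(x)-j_0$ lies between the two values $\mathcal N_0(x\pm C\vartheta r^2)$ when
$|x|\le r^2/2$. Integrating against $f'$ gives an error $O(\vartheta r^4)=O(N^{-1/10})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm3}}

We use the following result of Landon, Sosoe and Yau~\cite[Theorem 2.2]{LSY}. Let $D$
be a deterministic real diagonal matrix of size $\mathsf n$, with $\|D\|\le\mathsf n^C$ and
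$m_D(z)=\mathsf n^{-1}\tr(D-z)^{-1}$. Suppose that
$$c\le\Im m_D(x+i\eta)\le C\quad\text{for }\ |x|\le\gamma_2,\ \ \gamma_1\le\eta\le10,$$
where $\mathsf n^{-1+c}\le\gamma_1\le\mathsf n^{-c}$ and $\gamma_2\le\mathsf n^{-c}$. Let
$\mathsf n^c\gamma_1\le s\le\mathsf n^{-c}\gamma_2^2$ and $|x_0|\le\gamma_2/2$. Center the eigenvalues of
$D+(s/\mathsf n)^{1/2}\mathsf W$ at $x_0$ and multiply them by $\mathsf n\rho_s(x_0)$, where $\rho_s$ is
the density of the free convolution of the spectral measure of $D$ with the semicircle
law of variance $s$. Then all their correlation functions converge weakly to those of
$\Sine$ as $\mathsf n\to\infty$. Since $\Sine$ is determined by its correlation functions, the
point processes converge in law. As this holds along any sequence of data, the
convergence is uniform.

We take $D=\Pi h\Pi/N$, of size $\mathsf n=\operatorname{rank}\Pi\lesssim N$. By \eqref{4.1} and
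\eqref{4.15},
\begin{equation}\label{6.8}
\sum_{|x_j|\le N}\Im\frac1{x_j-w}=\frac1{4\pi}+o(1)+O\Bigl(\frac{\Im w}N\Bigr),\quad
\text{if }\ |\Re w|\le\frac N2,\ \ r^{1/2}\le\Im w\le N.
\end{equation}
Indeed, the sum over all $j$ with weights $\|P\psi_j\|_2^2$ is $n^{-1}\tr\Im\sG$, and the
terms with $|x_j|>N$ are dominated by $\Im w/N$ times the same sum at $w=iN$. It
follows that $\mathsf n\approx N$, and that the hypotheses hold with $\gamma_1=r^{1/2}/N$,
$\gamma_2=N^{-1/4}$ and $s=r\mathsf n/N^2$.

Let us find $\rho_s(x_0)$. By subordination~\cite{Bi}, there is a point
$z_*=x_*+i\eta_*$, $\eta_*\ge0$, with
$$|z_*-x_0|\le\sqrt s,\qquad s\,\mathsf n^{-1}\tr|D-z_*|^{-2}\le1,\qquad
\pi\rho_s(x_0)=\Im m_D(z_*).$$
If $\eta_*\le\gamma_1$, the second property would give
$s\Im m_D(x_*+i\gamma_1)\le\gamma_1$, which is false since $s\gg\gamma_1$. So \eqref{6.8} applies
at $w=Nz_*$, and
$$\mathsf n\rho_s(x_0)=N(\rho+o(1)),\qquad\rho=\frac1{4\pi^2}.$$

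Fix $0\le f\in C_0^\infty(\R)$ and let $\phi(\{x_j\})=\exp(-\sum f(x_j))$. Let
$y=\la^3/6\pi^2$. An eigenvalue $x=O(N^2)$ of \eqref{6.1} corresponds to the point
$y+\rho x+O(N^4/n)$ of $\Xi$. We now use Lemma~\ref{fesh} and the coupling given by
\eqref{6.3}. Outside an event of probability $O(1/N)$, we have $|\mathsf g|\le r$ and, for all
$\ell$,
\begin{equation}\label{6.9}
\phi(\Xi-y-3\rho N\ell)=\phi\Bigl(\rho\operatorname{spec}\bigl(\Pi_\ell h_\ell\Pi_\ell
+\sqrt r\,\mathsf W_\ell+\sqrt r\,\mathsf g-\omega_\ell\bigr)\Bigr)+o(1).
\end{equation}
Here the $\mathsf W_\ell$ are disjoint diagonal blocks of $\mathsf W$, so they are independent GOE
matrices. Condition on $\mathsf g$ and apply the result of \cite{LSY} with
$x_0=(\omega_\ell-\sqrt r\,\mathsf g)/N$. The main terms on the right of \eqref{6.9} are then
independent, take values in $[0,1]$, and have means $\E\phi(\Sine)+o(1)$.

The case $\ell=0$ shows that $\E\phi(\Xi-y)\to\E\phi(\Sine)$. As Laplace functionals determine
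convergence in law, this is the first assertion of the theorem.

For the second, put $\bar\phi(y)=N^{-1}\sum_\ell\phi(\Xi-y-3\rho N\ell)$. By Chebyshev's
inequality, for each $\e>0$ and large $y$,
\begin{equation}\label{6.10}
\PP\bigl(|\bar\phi(y)-\E\phi(\Sine)|>\e\bigr)\le C_\e/N.
\end{equation}
We can use the same $N=N_k$ for all $y\in[2^k,2^{k+1}]$, and $N_k$ grows geometrically.
By Fubini's theorem, Markov's inequality and the Borel--Cantelli lemma, almost surely
for all large $k$ the event in \eqref{6.10} occurs for at most a fraction $\e$ of
$y\in[2^k,2^{k+1}]$. On any subinterval, the integrals of $\bar\phi(y)$ and of $\phi(\Xi-y)$
differ by $O(N_k^2)=o(2^k)$. This proves \eqref{1.5} almost surely for our $\phi$.
Countably many such $\phi$ determine convergence in law, so the proof is complete. \qed

\begin{proof}[Proof of Corollary~\ref{cor1}]
By Proposition~\ref{propUV}, \eqref{3.5} and the min-max principle, almost surely
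$\#\{j:y_j\le Y\}\sim Y$. Let $\mu$ be the spacing distribution of $\Sine$, and let
$f,f_1\ge0$ be continuous and compactly supported, with $\int f_1=1$. We apply \eqref{1.5}
to truncations of the functional $\sum_jf_1(x_j)f(x_{j+1}-x_j)$, and find that
$$\liminf_{Y\to\infty}\frac1Y\sum_{y_j\le Y}f(y_{j+1}-y_j)\ge\int f\,d\mu.$$
So every vague limit of the empirical spacing distributions dominates $\mu$. Since it
has mass at most one, it equals $\mu$.
\end{proof}

\end{document}
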